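# Simply connected counterexamples to the Nash conjecture

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Chains of holomorphic discs. 3. Products and Steenrod squares. 4. Birational morphisms. 5. Rigid algebras. 6. Simply connected examples.

## 1. Introduction

Every closed manifold is the real locus of a smooth projective variety [Nash52, Tog73]. Nash asked whether, for a connected manifold, the variety can be chosen rational. This fails for surfaces [Com14]. It fails for threefolds by Kollár's real minimal model program, which starts with the classification of real terminal singularities [Kol98]. In higher dimensions Viterbo and Eliashberg excluded manifolds of negative curvature; see [Kha02]. Several weaker forms of the conjecture are true [BM92, Mik97, Kol02].

All the earlier counterexamples that I know depend on the fundamental group. The aim of this paper is to show that the conjecture also fails for simply connected manifolds. Cohomology always has coefficients in $\mathbb F_2$.

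**Theorem 1.1.** *For every positive multiple $n$ of 8 there is a closed, simply connected spin $n$-manifold $L$ with the following property. If $X$ is a smooth projective variety, birational to $\mathbb P^n$ over $\mathbb R$, then $H^*(X(\mathbb R))$ and $H^*(L)$ are not isomorphic as graded rings. In particular, $X(\mathbb R)$ is not homotopy equivalent to $L$.*

The obstruction is that the cohomology ring of $L$ has too few deformations.

**Definition 1.2.** Let $A$ be the cohomology ring of a closed connected manifold, and assume that it is generated by $V=A^2$. Write $A=S/I$, where $S=\operatorname{Sym}V=\mathbb F_2[x_i]$. Call $A$ *rigid* if the following hold.

1. Every $S$-linear map $I\to A$ of negative degree is induced by a derivation $\sum\alpha_i\,\partial/\partial x_i$ with $\alpha_i\in\mathbb F_2$.
2. If $g:A\to A$ is a linear map of negative degree and the bilinear map
$$\Phi_g:V\times V\to \operatorname{End}A,\qquad \Phi_g(x,y)=[g,x]\,y^2+x^2\,[g,y],$$
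factors through the product $V\otimes V\to A^4$, then $g=0$.

**Theorem 1.3.** *If $X$ is smooth, projective and birational to $\mathbb P^n$ over $\mathbb R$, with $n\ge 2$, then $H^*(X(\mathbb R))$ is not rigid.*

For the proof, take a smooth $W$ with birational morphisms to $X$ and to $\mathbb P^n$. In sections 2–3 I deform the cup product and the total Steenrod square of $W(\mathbb R)$, using holomorphic discs. The construction is semialgebraic and uses no virtual classes. The map to $X$ splits off a deformation of $H^*(X(\mathbb R))$ as a direct factor. If that ring is rigid, the deformed square of the point class, modulo $t^n$, has no term of degree one over $\mathbb P^n$. The line through two points gives such a term. Section 6 constructs the manifolds.

Several ideas come from elsewhere. Detecting irrationality by factors of quantum cohomology is the method of [KKPY25], based on the blow-up formula of [Iri23], both in characteristic zero. Quantum Steenrod operations are due to [Fuk97, Wil20], and their compatibility with the quantum connection to [SW22]. The square of the point class is used to detect curves in [She20, CGG22]. Symplectic theories with finite coefficients are developed in [BX26, BSWX26], and arc spaces compute toric quantum cohomology in [AK06]. Condition (1.2.1) is that of trivial negative tangents [IE78, Jel19]. None of these results is assumed here, and I do not compare the product below with Gromov–Witten theory.

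The proof does not decide whether $L$ is the real locus of a unirational or uniruled variety.

## 2. Chains of holomorphic discs

**Notation 2.1.** A *semialgebraic chain* of dimension $d$ is a semialgebraic set of dimension $\le d$, modulo sets of smaller dimension. Addition is symmetric difference. If the set is a manifold, a $(d-1)$-dimensional piece of its frontier occurs in the boundary iff the set has an odd number of local components at a general point of that piece. These chains compute Borel–Moore homology [BCR98, MP11]. I use two further facts.

1. A $d$-dimensional manifold which is the difference of two Nash sets is a cycle [BH61].
2. Every homology class of a compact Nash manifold is represented by a Nash map from a compact Nash manifold. This follows from [Thom54] and approximation.

From now on $W$ is a smooth projective variety, birational to $\mathbb P^n$ over $\mathbb R$, with canonical class $K$. Thus $W(\mathbb R)$ is connected and $\operatorname{Pic}W$ is free of finite rank. Choose a basis $H_1,\dots,H_\rho$ of very ample classes. It identifies $\operatorname{Hom}(\operatorname{Pic}W,\mathbb Z)$ with $\mathbb Z^\rho$. Set
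$$\Gamma=\{\gamma\in\mathbb Z^\rho: D\cdot\gamma\ge0\text{ for every base point free }D\}\subset\mathbb N^\rho .$$
Let $\Lambda\subset\mathbb F_2[[q_1,\dots,q_\rho]]$ be the ring of series with exponents in $\Gamma$, and $\mathfrak m$ its maximal ideal. A monomial ideal of $\Lambda$ always means its closure.

**2.2 (Discs).** Let $W^*$ be the variety of $\rho$-tuples of nonzero vectors which represent the same point of $W$ in the embeddings given by the $H_i$. It is a $\mathbb G_m^\rho$-torsor over $W$. Sections of $D$ are functions of multidegree $D$ on $W^*$. Let $\hat W$ be the closure of $W^*$ in affine space.

A *disc* is a holomorphic map $u(\zeta)$ from an open subset of $\mathbb C$ to $\hat W$ which commutes with conjugation and lies in $W^*$ outside a finite set. Near a point $z$ we can write $u=(\zeta-z)^\gamma\hat u$, with $\gamma\in\mathbb N^\rho$ and $\hat u(z)\in W^*$. If $\gamma\ne0$, then $z$ is a *base point* of *order* $\gamma$. The induced map to $W$ is denoted by $[u]$.

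Assume that $u_j\to u$ uniformly on a small neighborhood of $z$. After passing to a subsequence, the total base order of $u_j$ there is constant. Let $\gamma$ be the order of $u$ at $z$ minus this total. Let $s$ be a section of $D$ with $s\circ[u]\not\equiv0$. The argument principle, applied to $s(u_j)$, gives
$$\#\{\text{zeros of }s\circ[u_j]\}=\operatorname{ord}_z(s\circ[u])+D\cdot\gamma\qquad(j\gg0).\tag{2.2.1}$$
If $D$ is base point free, we can take $s$ nonzero at $[u](z)$. Hence $\gamma\in\Gamma$. The maximum principle then gives:

(2.2.2) *If $D$ is base point free and $D\cdot\gamma=0$, the composites of the $[u_j]$ with the morphism given by $D$ converge uniformly near $z$.*

The next construction is an analytic version of Drinfeld's proof [Dri02] of the theorem of Grinberg and Kazhdan [GK00].

**Construction 2.3 (Finite models).** A *chart* consists of a splitting $(x,y)$ of the affine coordinates, with $\dim\hat W$ coordinates in $x$, and multihomogeneous equations $g=(g_i)$ vanishing on $\hat W$, one for each coordinate in $y$. We require that $\Delta=\det g_y$ has positive degree in each of the $\rho$ groups of variables. This can be arranged by multiplying $g_1$ by suitable coordinates. Finitely many sets $(\Delta\neq0)$ cover $W^*$.

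Let $u_0$ be a disc near $0$ such that $\Delta(u_0)$ has finite order $e$, and fix $k\ge1$. Let $Z$ be the real algebraic set of tuples of polynomials $(P,p,\bar x,\bar y)$, where $P$ and $p$ are monic of degrees $k$ and $e$, $\deg\bar x<3e+k$, $\deg\bar y<2e+k$, and
$$p\mid\Delta(\bar x,\bar y),\qquad p^3P\mid(\operatorname{adj}g_y\cdot g)(\bar x,\bar y).$$
For $(P,u)$ near $(\zeta^k,u_0)$, let $p$ be the Weierstrass polynomial of $\Delta(u)$ and divide:
$$x(u)=\bar x+p^3P\,\xi,\qquad y(u)=\bar y+p^2P\,\upsilon .$$
The same construction applies at any real point. With complex coefficients it applies at a conjugate pair of points.

**Lemma 2.4.** *Use the uniform topology on a sufficiently small closed disc around $0$.*

1. *The map $(P,u)\mapsto((P,p,\bar x,\bar y),\xi)$ identifies a neighborhood of $(\zeta^k,u_0)$ with the product of an open subset of $Z$ and a ball in a Banach space.*
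2. *The base points of $u$, their orders, and $[u]$ modulo $P$ are semialgebraic functions of the point of $Z$.*
3. *Fix $P$, the base points and their orders, with sum $\gamma$. The corresponding subset of $Z$ is a manifold of dimension $\mathrm{const}+K\cdot\gamma$. Taking $[u]$ modulo $P$ is a submersion on it.*
4. *The germ of $Z$ at any nearby point is the product of the models at the distinct roots of $pP$.*

*Proof.* Taylor's formula shows that a disc gives a point of $Z$. Conversely, given a point of $Z$ and $\xi$, multiply the equation $g(x,\bar y+p^2P\upsilon)=0$ by $\operatorname{adj}g_y(x,\bar y)$ and divide by $p^3P$. It becomes
$$a+(\Delta/p)\,\upsilon+pP\,b(\upsilon)=0,$$
where $b$ is a polynomial in $\upsilon$. On a small disc $\Delta/p$ is a unit and $pP$ is small. The implicit function theorem gives a unique nearby solution, analytic in the data. The resulting $u$ maps to $\hat W$, since along the boundary circle $\Delta\ne0$ and so $(g=0)$ agrees with $\hat W$ there. This proves (1).

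The common divisor of each group of coordinates of $u$ divides $p$, and $u\equiv(\bar x,\bar y)$ modulo $p^2P$. This gives (2). Part (4) is the Chinese remainder theorem.

In (3) the discs are $u=\beta\hat u$, where $\beta$ is a fixed $\rho$-tuple of polynomials and $\hat u$ runs through the Banach manifold of maps to $W^*$. On this manifold both $\xi$ and the jet map are submersions, and the latter factors through $Z$. It remains to find the index of $d\xi$. Up to a constant it is the index of $\delta\hat u\mapsto\delta x$, which is minus the number of zeros of the determinant of this map.

The canonical bundle of $W^*$ has a generator of multidegree $-K$. If $w$ is the sum of the multidegrees of the coordinates $x$, their Jacobian $\mathrm{Jac}$ has multidegree $w+K$. Up to a unit the determinant is therefore
$$\beta^w\,\mathrm{Jac}(\hat u)=\beta^{-K}\,\mathrm{Jac}(u).$$
The winding number of $\mathrm{Jac}(u)$ along the boundary circle is constant, so there are $\mathrm{const}-K\cdot\gamma$ zeros. ∎

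**Definition 2.5.** Let $T$ be a compact semialgebraic set with finitely many continuous semialgebraic functions $z_i:T\to\mathbb R$, the *marked points*. Let $J_m$ be the manifold of real $m$-jets of arcs in $W$. A *cell* $\sigma$ consists of

- a semialgebraic set $T'\subset T$ on which the $z_i$ take $l$ distinct values, with a constant pattern of coincidences;
- orders $\gamma_1,\dots,\gamma_l$ at these values, with sum $\gamma(\sigma)$;
- a semialgebraic set $C\subset T'\times J_m^{\,l}$.

Its *points* are the pairs $(\tau,u)$, where $u$ is a disc defined near the marked points, with the given base orders and no other base points, such that $\tau$ and the jets of $[u]$ lie in $C$. Set
$$\dim\sigma=\dim C-l\dim J_m+K\cdot\gamma(\sigma).$$
*Chains* are formed from cells as in (2.1). We allow finitely many cells for each total order, and we identify $C$ with its preimages in higher jet spaces.

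The *finite model* at a pair $(\tau_0,u_0)$ is the product of the models (2.3) at the points $z_i(\tau_0)$, pulled back to $T$ by setting $P=\prod(\zeta-z_i(\tau))^{m+1}$ in each factor, for $m\gg0$. By (2.4), a cell gives in it a semialgebraic chain of dimension $\dim\sigma+\mathrm{const}$.

**Proposition 2.6.** *There is an operator $\partial$ on chains which is the ordinary boundary in every finite model. In particular $\partial^2=0$.*

*Proof.* Subdivide so that $\sigma$ is a manifold. Fix a pattern of coincidences and the base orders of $u_0$, and use finitely many charts with $\Delta(\hat u_0(z_i))\ne0$. In each of them $e$ is fixed, and the point of $Z$ given by $u_0$ depends on a finite jet of $\hat u_0$. Thus the number of local components of $\sigma$ at $(\tau_0,u_0)$ is a semialgebraic function of $\tau_0$ and finite jets. By (2.4.1) it can be computed in the space of all discs. So it does not depend on the chart, and it is unchanged if $u_0$ is multiplied by units. Let $\partial\sigma$ be the sum of the frontier cells of dimension $\dim\sigma-1$ on which this number is odd.

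We have to show that in a finite model there is no further boundary, made of discs with an unmarked base point. At any point, use (2.4.4) to split off the factors belonging to unmarked roots of $p$. In such a factor $\sigma$ is the set of discs without base points. This is a manifold of pure dimension and Zariski open, hence a cycle by (2.1.1). So the boundary is the product of these cycles with the boundary in the marked factors. Its general points have no unmarked base points. ∎

**2.7 (Rules).** The following can now be checked in the finite models.

1. Chains with disjoint sets of marked points can be multiplied, and the Leibniz rule holds. A marked point which carries no condition can be dropped.
2. $\partial$ commutes with translation and reflection of $\zeta$, and with multiplying discs by $(\zeta-z_i)^\gamma$. It commutes with push-forward along a map of parameter spaces through which the marked points factor.
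3. Let $T$ be a compact Nash manifold. A submanifold of $T\times J_0$ which is a difference of Nash sets gives a cycle, by (2.1.1).
4. For a family of chains $c_r$, $0<r\le1$, let $\lim c_r$ be the part of its boundary over $r=0$. Then $\partial^2=0$ shows that $\lim$ commutes with $\partial$. It also commutes with products of families whose marked points stay apart. Indeed, the multiplicity of a limit is the intersection number of $c_r$ with a small transversal, and these numbers multiply.

## 3. Products and Steenrod squares

Fix an integer $N>5n$. For a cohomology class $a$ of degree $d$ write $\operatorname{St}(a)=\sum \operatorname{Sq}^i(a)\,t^{d-i}$, where $\deg t=1$.

**Definition 3.1.** A *Steenrod system* over a local $\mathbb F_2$-algebra $k$ consists of:

1. a commutative $k$-algebra $R$, free of finite rank, and a free $k[t]/(t^N)$-module $M$ with $M/tM=R$;
2. $k[t]$-linear operators $Q_x$ on $M$, for $x\in R$, such that
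$$Q_{x+y}=Q_x+Q_y,\qquad Q_{xy}=Q_xQ_y,\qquad Q_c=c^2\ \ (c\in k),$$
and $Q_x$ is multiplication by $x^2$ modulo $t$;
3. a $k$-linear operator $\nabla$ on $M$ which commutes with all $Q_x$, satisfies $[\nabla,t]=t^2$, and modulo $t$ is multiplication by an element of $R$.

Such systems admit base change. An idempotent $e\in R$ defines a *direct factor* $(eR,Q_eM)$. If $A$ is a cohomology ring generated in degree 2, its *classical system* is $(A,\ A[t]/(t^N),\ \operatorname{St},\ t^2\partial_t)$.

**Theorem 3.2.** *There is a Steenrod system $(\mathcal H,M,Q,\nabla)$ over $\Lambda$ such that, modulo $\mathfrak m$, $\mathcal H$ is the ring $H^*(W(\mathbb R))$, $M$ is $H^*(W(\mathbb R))[t]/(t^N)$, and $Q_x$ is multiplication by $\operatorname{St}(x)$.*

*Proof.* *The modules.* Let $\mathcal C(T)$ be the complex of chains over $T$ with the single marked point $0$ and orders in $\Gamma$. Its elements are series $\sum q^\gamma c_\gamma$, where $c_\gamma$ is a chain on some $T\times J_m$. By (2.2) and (2.7.2), $\partial$ is $\Lambda$-linear, and modulo $\mathfrak m$ it is the ordinary boundary. Grade by codimension, so that $\deg q^\gamma=-K\cdot\gamma$.

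Let $\mathcal H$ be the homology of $\mathcal C=\mathcal C(\text{point})$. Since $J_m\to W(\mathbb R)$ is a tower of affine bundles, $\mathcal C$ modulo $\mathfrak m$ computes $H^*(W(\mathbb R))$. Represent a class by a Nash map $f:Y\to W(\mathbb R)$. By (2.7.3) the cell $\{(y,u):[u](0)=f(y)\}$ is a cycle, and its push-forward to $\mathcal C$ lifts the class. Subtracting such lifts order by order shows that $\mathcal H$ is free on the lifts of a basis. The same holds modulo any monomial ideal.

Let $\iota$ be the reflection $\zeta\mapsto-\zeta$, combined on $\mathcal C(S^N)$ with the antipodal map. Let $\bar M$ be the homology of $\mathcal C(S^N)^\iota$, and let $t$ be the connecting map of
$$0\to\mathcal C(S^N)^\iota\to\mathcal C(S^N)\xrightarrow{\,1+\iota\,}\mathcal C(S^N)^\iota\to0 .$$
Modulo $\mathfrak m$ we get $H^*(W(\mathbb R)\times\mathbb{RP}^N)$. The products of the above lifts with the spheres $S^j\subset S^N$ are invariant cycles. Hence $\bar M$ is free over $\Lambda[t]/(t^{N+1})$. Set $M=\bar M/t^N\bar M$. Forgetting invariance and projecting $H(\mathcal C(S^N))=\mathcal H\otimes H^*(S^N)$ to $\mathcal H$ identifies $M/tM$ with $\mathcal H$.

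*The product.* Put $x$ at the point $r$ and $y$ at $0$, and let $x*y$ be the limit as $r\to0$. This is a $\Lambda$-bilinear chain map, with unit the whole jet space.

Put three cycles $x,y,z$ at $r_2,r_1,0$, over the triangle $0<r_1<r_2<1$. The boundary over the edge $r_1=0$ is the family with $x$ at $r_2$ and $y*z$ at $0$. Over the edge $r_1=r_2$ it is the family with $x*y$ at $r_1$ and $z$ at $0$. The equation $\partial^2=0$ over the vertex $r_1=r_2=0$ says that $x*(y*z)+(x*y)*z$ is a boundary. So $*$ is associative.

We have $\iota(x*y)=\iota y*\iota x$. Since $\iota$ fixes the lifts, $*$ is commutative on $\mathcal H$.

*The squares.* For $a,b\in\mathcal C$ and $y\in\mathcal C(S^N)$, let $\langle a,y,b\rangle$ be the limit of $a,y,b$ placed at $-r,0,r$. For a cycle $x$ and an invariant cycle $y$ set
$$Q_xy=\langle\iota x,y,x\rangle .$$
The defect of additivity is $(1+\iota)\langle\iota x,y,x'\rangle$. It is killed by $t$ in $\bar M$, so it vanishes in $M$.

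Let $x=\partial b$. Then $Q_xy=\partial c$ for $c=\langle\iota b,y,\partial b\rangle$, and $(1+\iota)c=\partial\langle\iota b,y,b\rangle$. The chain $\langle\iota b,y,b\rangle$ is invariant, so it equals $(1+\iota)c'$ for some $c'$. Now $c+\partial c'$ is invariant and has boundary $Q_xy$. Thus $Q_x$ depends only on the class of $x$.

By (2.7.2), $Q_{q^\gamma x}=q^{2\gamma}Q_x$. The triangle argument with points $\pm r_1,\pm r_2$, together with (2.7.4), gives $Q_{x*x'}=Q_xQ_{x'}$. The same argument without symmetry shows that $Q_x$ is multiplication by $x*x$ modulo $t$.

*Reduction modulo $\mathfrak m$.* Here only discs without base points occur. Their restrictions to $(P=0)$ form a manifold fibered over $r\in[0,1]$, on which the values at the marked points are continuous. So the limit of a class pulled back from $W(\mathbb R)^2$ or $W(\mathbb R)^3$ is its restriction to the diagonal. This gives the cup product and, equivariantly, Steenrod's definition of $\operatorname{St}(x)\,y$.

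*The operator $\nabla$.* Consider pairs $(u,\pm1)$, on which a $\rho$-tuple of units $\lambda(\zeta)$ acts by multiplying $u$ and changing the sign by the sign of $\lambda(0)^K$. Define cells for these pairs as before, with the jets at $0$ taken in the corresponding double cover of $W(\mathbb R)$. The finite models are simply doubled. We obtain a complex $\tilde{\mathcal C}(S^N)$ with a free action of $G=\langle\iota,d\rangle\cong(\mathbb Z/2)^2$, where $d$ changes the sign.

The homology of its invariants is $\bar M$, so $H^*(G)$ acts on $\bar M$ by connecting maps. The character with kernel $\langle d\rangle$ acts as $t$. Let $\nabla_0$ be the action of the character with kernel $\langle\iota\rangle$.

The chain map $Q_x$ is $G$-equivariant, so it commutes with $\nabla_0$. Likewise, on $\mathcal H$ the operator $\nabla_0$ commutes with every $x*$, so it is multiplication by $\nabla_0(1)$. Since $(-\zeta)^\gamma=(-1)^\gamma\zeta^\gamma$, we have $q^\gamma\iota=d^{K\cdot\gamma}\iota\,q^\gamma$. Therefore
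$$[\nabla_0,q^\gamma]=(K\cdot\gamma)\,t\,q^\gamma .$$
Let $\epsilon$ multiply a homogeneous element by its degree modulo 2. It commutes with the $Q_x$, since these preserve parity. Then $\nabla=\nabla_0+t\epsilon$ has the required properties. ∎

## 4. Birational morphisms

**Notation 4.1.** Let $\pi:W\to X$ be a birational morphism to a smooth projective variety, and $D$ the pull-back of a very ample class. Let $\mathfrak a_j\subset\Lambda$ be the ideal of series all of whose terms have $D\cdot\gamma\ge j$. For a real point $w$ outside the exceptional set, let $\mathrm{pt}_w\in\mathcal H$ be the class of the cell $\{[u](0)=w\}$.

**Lemma 4.2.** *Modulo $\mathfrak a_1$, the class $\mathrm{pt}_w$ is locally constant in $w$, it spans an ideal, and $Q_{\mathrm{pt}_w}(1)\in t^nM$.*

*Proof.* Work modulo $\mathfrak a_1$. By (2.2.2), a convergent sequence of discs through points near $w$ converges uniformly in $X$. Hence it converges uniformly in $W$, and acquires no new base point. So for such chains boundaries and limits are the ordinary ones. This gives the first claim.

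The cycles $x*\mathrm{pt}_w$ and $Q_{\mathrm{pt}_w}(1)$ lie in the affine space of jets at $w$, so they are multiples of $\mathrm{pt}_w$. The second one has degree $2n$ and involves no $q$. ∎

**Proposition 4.3.** *Let $X=\mathbb P^n$, and let $D=h$ be the pull-back of the hyperplane class. For general $w$, the element $Q_{\mathrm{pt}_w}(1)$ of $M/t^nM$ is zero modulo $\mathfrak a_1$ and nonzero modulo $\mathfrak a_2$.*

*Proof.* By (4.2) it is enough to show that $\mathrm{pt}_w*\mathrm{pt}_w\ne0$ modulo $\mathfrak a_2$. Choose $w'\ne w$ near $w$ such that $\pi$ is an isomorphism over a neighborhood of the line $\ell$ through their images. This is possible since $\pi^{-1}$ is defined outside codimension 2. We compute $\mathrm{pt}_{w'}*\mathrm{pt}_w$. By (2.2.2) it has no term with $h\cdot\gamma=0$.

Assume that $[u_j](0)=w$, $[u_j](r_j)=w'$ and $u_j\to\zeta^\gamma\hat u$, with $h\cdot\gamma=1$. The sections of $h$ give maps $v_j$ to $\mathbb C^{n+1}$ which converge to $\zeta\hat v$, where $\hat v(0)\ne0$. Regard $w,w'$ as vectors and write
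$$v_j=\alpha_j(r_j-\zeta)\,w+\beta_j\zeta\,w'+\zeta(\zeta-r_j)\,k_j(\zeta).$$
The $k_j$ are bounded, and $|\alpha_j|+|\beta_j|$ is bounded away from $0$. On a small disc the last term is therefore small compared with the sum of the first two. Thus $[u_j]$ stays near $\ell$. By (2.2.1), $\gamma$ is zero on the exceptional divisors, so it is the class of $\ell$.

The computation is now the same as in $\mathbb P^n$. There the conditions are linear in $v$. Their limit is $v(0)=0$, $v'(0)\in\langle w,w'\rangle$, with multiplicity one. Hence
$$\mathrm{pt}_{w'}*\mathrm{pt}_w\equiv q^{\ell}\,[\ell(\mathbb R)]\pmod{\mathfrak a_2}.$$
By (4.2), replacing $w'$ by $w$ changes this by a multiple of $\mathrm{pt}_w$. Finally $[\ell(\mathbb R)]\ne0$ in $H_1(W(\mathbb R))$, since $h\cdot\ell=1$. ∎

**4.4 (Change of variables).** Return to a general $\pi$, with exceptional prime divisors $E_i$ over $\mathbb R$. We have
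$$\operatorname{Pic}W=\pi^*\operatorname{Pic}X\oplus\bigoplus\mathbb ZE_i,\qquad K=\pi^*K_X+\sum a_iE_i,\quad a_i>0.$$
Let $N_0\subset\mathbb Z^\rho$ be the annihilator of $\pi^*\operatorname{Pic}X$. The elements $\gamma\in\Gamma$ with $D\cdot\gamma=0$ lie in $N_0$. They generate it, since they are the lattice points of a cone containing all contracted curves.

I use two facts from [DL99, §§3–4]. First, for $m\ge2e$, the $m$-jets along which the Jacobian of $\pi$ has order $e$ form a union of fibers of the map to the jets of $X$, and these fibers are affine spaces of dimension $e$. Second, the arcs with contact at least $m$ with a given divisor have codimension tending to infinity with $m$.

So we can subdivide any cell $\sigma$ until the contact orders with the $E_i$ at the marked points are constant. Let $\kappa\in N_0$ be such that $E_i\cdot\kappa$ is the sum of these orders, and set $\gamma^X(\sigma)=\gamma(\sigma)+\kappa$. The images of the jets form a cell $\pi\sigma$ of discs in $X$ without base points, and
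$$\dim\pi\sigma=\dim\sigma-K\cdot\gamma^X(\sigma).\tag{4.4.1}$$

**Lemma 4.5.** *Consider the cells $\sigma'$ of $\partial\sigma$ with $D\cdot\gamma(\sigma')=D\cdot\gamma(\sigma)$. They satisfy $\dim\pi\sigma'\le\dim\pi\sigma-1$. Those for which equality holds have $\gamma^X(\sigma')=\gamma^X(\sigma)$, and their images add up to the ordinary boundary of $\pi\sigma$.*

*Proof.* We may assume that $\sigma$ and $\pi\sigma$ are manifolds. Let points $u_j$ of $\sigma$ converge to a point of any frontier cell $\sigma'$ of the same $D$-degree. By (2.2.1),
$$\gamma^X(\sigma')=\gamma^X(\sigma)+\kappa',$$
where $\kappa'\in N_0$ and $E_i\cdot\kappa'\ge0$ counts the intersections of $[u_j]$ with $E_i$ at unmarked points. We have $K\cdot\kappa'>0$ unless $\kappa'=0$, and (4.4.1) gives
$$\dim\pi\sigma'\le\dim\pi\sigma-1-K\cdot\kappa' .$$
This proves the first two claims. By (2.2.2) the maps $\pi[u_j]$ converge uniformly.

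Conversely, let points $v_j$ of $\pi\sigma$ converge to a general point $v$ of a codimension one face. Their lifts to $W$ converge on small annuli around the marked points. Their intersection numbers with the $E_i$ are bounded, because $v$ has finite contact with the image of the exceptional set. After passing to a subsequence, each projective coordinate which is not identically zero on the lift of $v$ has a constant number of zeros on the lifts of the $v_j$. Lift further to $\hat W$, with the base points prescribed by $\sigma$, so that one such coordinate in each group is a monic polynomial with all its roots in the disc. By the maximum principle these discs converge to a point of the frontier of $\sigma$ over $v$.

Since $v$ is general, the inequality above forces $\kappa'=0$. This determines the base orders of the limit, so there is exactly one cell $\sigma'$ over the face. Modulo units, $\pi$ is then a homeomorphism between the germs of $\sigma\cup\sigma'$ and $\pi\sigma\cup\pi\sigma'$. Thus the numbers of local components agree. ∎

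**Proposition 4.6.** *Assume that $A=H^*(X(\mathbb R))$ is generated in degree 2. Let $k$ be the fraction field of $\mathbb F_2[[q_1,\dots,q_\rho]]$. For $b\gg0$, embed*
$$\Lambda\to k((\eta)),\qquad q^\gamma\mapsto\eta^{\,b\,D\cdot\gamma}q^\gamma .$$
*Then the system (3.2) has a direct factor over $k((\eta))$ with the following property. After replacing $t$ by $t/\eta$ and $\nabla$ by $(\nabla+ct)/\eta$, for some $c\in k$, it is the generic fiber of a Steenrod system over $k[[\eta]]$ whose special fiber is the classical system of $A$ over $k$.*

*Proof.* *A filtration.* Let $\Lambda'$ be obtained from $\Lambda/\mathfrak a_1$ by inverting the monomials. Extend the complexes to $\Lambda'$, and let $F^i$ be spanned by the cells $\sigma$ for which $\pi\sigma$ has codimension $\ge i$.

An arc in $X$ which is not contained in the image of the exceptional set lifts uniquely to $W$. For given $i$ only finitely many $\kappa$ occur. Hence $\sigma\mapsto q^{\gamma^X(\sigma)}\pi\sigma$ identifies $F^i/F^{i+1}$ with the series of codimension $i$ chains on the jet spaces of $X$. By (4.5), $\partial F^i\subset F^{i+1}$, and the leading part of $\partial$ is the ordinary boundary.

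Every class in $A$ is the leading part of a cycle. To see this, represent it by a Nash map $f:Y\to X(\mathbb R)$ in general position, and apply (2.7.3) to
$$\{(y,u):\ \pi[u](0)=f(y),\ [u](0)\notin\textstyle\bigcup E_i\}.$$
In the equivariant case take products with spheres. So both spectral sequences degenerate, and the induced filtrations on homology satisfy
$$\operatorname{gr}(\mathcal H\otimes\Lambda')=A\otimes\Lambda',\qquad \operatorname{gr}(\bar M\otimes\Lambda')=A[t]/(t^{N+1})\otimes\Lambda' .$$
In particular the filtrations become constant. Divide by their last terms, reduce modulo $t^N$ and tensor with $k$. Call the results $R_0$ and $M_0$.

By (4.5), the product and $Q$ are filtered, and their leading parts are the cup product and $\operatorname{St}$ on $X(\mathbb R)$. The connecting map $\nabla_0$ raises the filtration by at least one, hence so does $\nabla$. Write the leading part of $\nabla$ as $t^2\partial_t+\Theta$. Then $\Theta$ is $k[t]$-linear of degree 1 and commutes with $\operatorname{St}(A)$. As $N>5n$, this holds without truncation. Since $\operatorname{St}(A)$ generates $A[t^{\pm1}]$, the operator $\Theta$ is multiplication by $\Theta(1)=ct$ for some $c\in k$.

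*The quotient is a direct factor.* Map $\Lambda\to k[[T]]$ by $q^\gamma\mapsto T^{D\cdot\gamma}q^\gamma$. Then $R_0$ is a local quotient of the special fiber $\mathcal H\otimes k$. That fiber is a Frobenius algebra, because $\mathcal H/\mathfrak m\mathcal H$ is one by Poincaré duality. So the local factor which maps onto $R_0$ has a unique minimal ideal.

By (4.2), $\mathrm{pt}_w$ spans an ideal, and its image in $R_0$ is nonzero. It therefore spans this minimal ideal, and the map from the local factor to $R_0$ is injective. Thus $R_0$ is a direct factor. The corresponding factor of $M\otimes k$ maps onto $M_0$ and has the same rank, so it equals $M_0$. The idempotent lifts to $k[[T]]$.

*Rescaling.* Choose compatible bases of the lifted factor which at $T=0$ lift a homogeneous basis of $A$ and respect the filtrations. Divide the basis vectors of degree $i$ by $\eta^i$, replace $t$ and $\nabla$ as in the statement, and set $T=\eta^b$. For $b\gg0$ all structure constants lie in $k[[\eta]]$. Modulo $\eta$ only the leading parts at $T=0$ survive. ∎

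## 5. Rigid algebras

The weight argument in the next proof follows the idea of [Jel19].

**Proposition 5.1.** *Let $A$ be rigid with top degree $n$, and let $k$ be a field of characteristic 2. Consider a Steenrod system over $k[[\eta]]$ whose special fiber is the classical system of $A$. Then it has an element $s\ne0$ with $Q_s\equiv0\pmod{t^n}$.*

*Proof.* A Steenrod system with underlying spaces $A$ and $A[t]/(t^N)$ is given by the matrix coefficients of its product, of the $Q_a$ for $a$ in a homogeneous basis, and of $\Theta=\nabla-t^2\partial_t$. The axioms define an affine scheme $\mathcal Y$ over $\mathbb F_2$. The classical degrees of these three operations are $0$, $2\deg a$ and $1$. Give a coefficient *weight* $\mu$ if the degree of its term is lower than the classical one by $\mu$. The equations of $\mathcal Y$ are homogeneous, and the classical point $y_0$ has nonzero coordinates only in weight $0$.

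Let $\mathcal G$ be the smooth group of changes of basis of $M$ which fix $1\in R$, together with additions of scalars to $\nabla$.

*Claim. Every tangent vector to $\mathcal Y$ at $y_0$ of weight $\mu>0$ is tangent to the $\mathcal G$-orbit.*

By (1.2.1), every first order deformation of negative degree of the algebra $A$ is trivial. So we may assume that the product is unchanged. Let $\delta(a)$ and $\theta$ be the variations of $Q_a$ and $\Theta$. Then $\delta\equiv0$ modulo $t$, and
$$\delta(ab)=\delta(a)\operatorname{St}(b)+\operatorname{St}(a)\delta(b),\qquad t^2\partial_t\delta(a)=[\theta,\operatorname{St}(a)].$$
For degree reasons the truncation at $t^N$ plays no role. Modulo $t$, the operator $\theta$ is multiplication by an element of degree $1-\mu$. After subtracting a scalar, $\theta=t\theta'$.

If $\mu$ is odd, then $\delta$ and $\theta'$ contain only odd powers of $t$. Hence $\delta(a)=[\theta',\operatorname{St}(a)]$ and $\theta=t^2\partial_t\theta'$. This is the effect of the infinitesimal change of basis $\theta'$.

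Let $\mu$ be even. Then $\delta$ is a polynomial in $\lambda=t^2$, so $\theta$ commutes with $\operatorname{St}(A)$. Thus $\theta$ is multiplication by an element of negative degree, and $\theta=0$.

For $x\in V$ we have $\operatorname{St}(x)=x^2+\lambda x$. Assume that $\delta\ne0$, and let $j\ge1$ be the largest $\lambda$-degree of the $\delta(x)$, $x\in V$. For $a\in A^{2i}$, let $\delta_0(a)$ be the coefficient of $\lambda^{j+i-1}$ in $\delta(a)$. Then
$$\delta_0(ab)=\delta_0(a)\,b+a\,\delta_0(b).$$
So $\delta_0(a)=[g,a]$, where $g(a)=\delta_0(a)(1)$, and $g$ has negative degree. If $j\ge2$, the change of basis $\lambda^{j-1}g$ lowers $j$ and does not affect the product or $\theta$.

We are left with $\delta(x)=\lambda[g,x]$. The coefficient of $\lambda$ in $\delta(xy)$ is then $\Phi_g(x,y)$. So $\Phi_g$ factors through the product, and $g=0$ by (1.2.2). This proves the claim.

Let $\mathcal T^+$ be the positive weight part of the tangent space. Intersect $\mathcal Y$ with a homogeneous affine subspace through $y_0$ complementary to $\mathcal T^+$, and call the result $\mathcal Y'$. By the claim and Hensel's lemma, an element of $\mathcal G(k[[\eta]])$ moves our system into $\mathcal Y'$.

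The cotangent space of $\mathcal Y'$ at $y_0$ is spanned by functions of weight $\le0$. A function of positive weight therefore lies in every power of the maximal ideal, and it vanishes on our system. So, in the new basis, no operation has terms of degree lower than the classical one.

Let $s$ be the basis element of degree $n$. The coefficient of $t^j$ in $Q_s$ raises degrees in $A$ by at least $2n-j$. It is zero for $j<n$. ∎

**5.2 (Proof of Theorem 1.3).** Assume that $H^*(X(\mathbb R))$ is rigid. Resolving the graph of a birational map, we get a smooth projective $W$ with birational morphisms to $X$ and to $\mathbb P^n$. Let $h$ be the pull-back of the hyperplane class, and set
$$\phi(x)=Q_x(1)\in M/t^nM .$$

Choose a basis $e_0=\mathrm{pt}_w,e_1,\dots,e_r$ of $\mathcal H$, where $w$ is general and $e_1,\dots,e_r$ lift homogeneous classes of degree $<n$. For a class $a$ of degree $d$, the term of $\operatorname{St}(a)$ of lowest cohomological degree is $t^da$. Hence $\phi(e_1),\dots,\phi(e_r)$ are independent modulo $\mathfrak m$, and they form part of a $\Lambda$-basis of $M/t^nM$.

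By (4.6) and (5.1) there is a nonzero $s=\sum s_ie_i$ with $s_i\in k((\eta))$ such that $\sum s_i^2\phi(e_i)=0$. Necessarily $s_0\ne0$, and we may take $s_0=1$. Thus
$$\phi(\mathrm{pt}_w)=\sum_{i\ge1}a_i\,\phi(e_i),$$
where the $a_i\in\Lambda$ become squares in $k((\eta))$.

The derivation $q^\gamma\mapsto(h\cdot\gamma)q^\gamma$ extends to $k$, and coefficientwise to $k((\eta))$. It kills squares, so every term of every $a_i$ has even $h$-degree. By (4.3), $\phi(\mathrm{pt}_w)$ has no term of $h$-degree $0$, so neither do the $a_i$. Therefore all terms of $\phi(\mathrm{pt}_w)$ have $h$-degree at least 2. This contradicts (4.3). ∎

## 6. Simply connected examples

**Construction 6.1.** Let $F_1\to\mathbb{CP}^1$ be the blow-up of $\mathbb{CP}^2$ at a point, with its ruling. Set $Y=(F_1\times_{\mathbb{CP}^1}F_1)\times\mathbb{CP}^1$. This is a simply connected 8-manifold with cohomology ring
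$$B=\mathbb F_2[a,b,c,d]/(a^2,\ b^2+ab,\ c^2+ac,\ d^2).$$
It is spin, since $w_2=a+a=0$. In this section a lower index $j$ on a graded ring means cohomological degree $2j$.

Let $\Omega=(\mathbb Z/4)^{12}\times\mathbb Z/8$. A *line* is a subset on which all coordinates but one are fixed. Lines in the first 12 directions are *short*, and those in the last direction are *long*. Two points are *distant* if they differ in at least two coordinates.

On a line in direction $\nu$, label the point $i$ by $a,b,c$ or $d$ according to the residue modulo 4 of $\nu$ plus the sum of the coordinates of $i$. Each label occurs once on a short line. It occurs twice on a long line, at *twins* $i,i'$. Each point has each label on exactly three short lines.

Take the connected sum of copies of $Y$, one for each line $e$. In its $H^2=\bigoplus_eB_1$, let $x_i$ be the class whose $e$-component is the label of $i$ if $i\in e$, and $0$ otherwise. The $x_i$ are independent. Let $V$ be their span.

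Lift a basis of the annihilator of $V$ to part of a basis of the integral second homology, and represent it by disjoint embedded 2-spheres. Their normal bundles are trivial. Let $L$ be the result of surgery on them.

The trace of the surgery is obtained from the connected sum by attaching 3-handles, and from $L$ by attaching 6-handles. So $L$ is simply connected and spin. Its ring $A=H^*(L)$ has no odd part, and
$$A_1=V,\qquad A_2=\bigoplus_eB_2,\qquad A_3=V^*,\qquad A_4=\mathbb F_2,$$
with products computed line by line. The summand $B_2$ of a line is spanned by the products $x_ix_j$ of its points with different labels. The summand $B_3$ of a short line maps onto the span of the dual basis vectors $x_i^*$ of its points. Hence $A$ is generated by $V$.

I use two remarks repeatedly.

1. A point off a line is distant from all but at most one of its points.
2. Let $v\in V$. If the $e$-component of $x_kv$ vanishes for two points $k$ of a short line $e$, then $v$ involves no variable of $e$. Indeed, the annihilators of $a,b,c,d$ in $B_1$ are spanned by $a$, $a+b$, $a+c$, $d$ respectively.

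**Proposition 6.2.** *$A$ satisfies (1.2.1).*

*Proof.* The space $I_2$ is spanned by three kinds of elements:

- (i) the monomials $x_ix_j$ with $i,j$ distant;
- (ii) the relations between square free quadratic monomials on one long line;
- (iii) the elements $f_i=x_i(x_i+x_{i'}+\sum x_m)$, where $m$ runs through the points labeled $a$ on those short lines on which $i$ has label $b$ or $c$.

Let $\varphi:I\to A$ be homogeneous of negative degree. First we make it vanish on $I_2$. I treat the case $\varphi(I_2)\subset V$. If $\varphi(I_2)\subset A_0$, the same relations give $\varphi(I_2)=0$ at once.

If $j$ and $k$ are distant from $i$, then
$$x_k\varphi(x_ix_j)=x_j\varphi(x_ix_k).$$
By (6.1.1–2), $\varphi(x_ix_j)$ involves no variable of any short line which misses $i$ and $j$. So $\varphi(x_ix_j)=\alpha_{ij}x_j+\alpha_{ji}x_i$. The same equation gives $\alpha_{ij}=\alpha_{ik}$ whenever $j,k$ have different labels on a common line. The points distant from $i$ are connected by such steps, as one sees by moving one coordinate at a time to $i+(1,\dots,1)$. Thus $\alpha_{ij}=\alpha_i$. After subtracting $\sum\alpha_i\,\partial/\partial x_i$, the map $\varphi$ vanishes on type (i).

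Let $f$ be of type (ii), on the long line $e$. For $k\notin e$, the product $x_kf$ lies in the ideal generated by type (i). So $x_k\varphi(f)=0$, and $\varphi(f)=0$ by (6.1.2).

Similarly $x_k\varphi(f_i)=0$ for $k$ distant from $i$, so $\varphi(f_i)$ is a multiple of $x_i$. Take $k\ne i,i'$ on the long line through $i$. Then $x_kf_i$ lies in the ideal generated by types (i) and (ii), while $x_kx_i\ne0$ in $A$. Hence $\varphi(f_i)=0$.

Next work in $S'=S/(I_2)$. A square free quadratic monomial on a line $e$ is killed by every variable off $e$. It follows that, for distinct $j,k\in e$, the product $x_k^2x_j$ can be reduced by the relations of $B$. Hence $S'_3$ is spanned by one copy of $B_3$ for each line, $S'_4$ is spanned by one copy of $B_4$ for each line, and $S'_5=0$. The variables act on these copies through their labels.

Let $s_{e,i}$ be the element in the copy of $B_3$ for $e$ which is dual to the label of $i$. Its image in $A_3$ is $x_i^*$ if $e$ is short, and $x_i^*+x_{i'}^*$ if $e$ is long. So the kernel of $S'_3\to A_3$ is spanned by the elements
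$$s_{e',i}+s_{e'',i}\qquad\text{and}\qquad s_{e,i}+s_{e',i}+s_{e'',i'}\qquad(e\text{ long};\ e',e''\text{ short}).$$
Their products with $x_i$ are the sums of the top classes of two intersecting lines. These span the kernel of $S'_4\to A_4$. Thus the displayed elements generate $I/(I_2)$.

Each of them is killed in $S'$ by all $x_j$ with $j\neq i,i'$. The same is then true of its image under $\varphi$, so this image is killed by $A_2$. It lies in $A_{\le2}$, hence it is zero by Poincaré duality. ∎

**Proposition 6.3.** *$A$ satisfies (1.2.2).*

*Proof.* We start with a remark.

(6.3.1) *If $v\in A_0\oplus V$ is homogeneous and $x_k^2v=0$ for all $k$ distant from $i$, then $v\in\langle x_i\rangle$.*

Let $m\ne i$. On one of the three short lines where $m$ has label $d$, the point $k$ labeled $b$ is distant from $i$. If $l$ is the point labeled $c$ on this line, then $x_k^2x_l=x_m^*$. So $v$ is not a nonzero constant, and it does not involve $x_m$. This proves (6.3.1).

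Let $g$ be as in (1.2.2); we may assume that it is homogeneous. Then $\Phi_g$ is symmetric. For $k$ distant from $i$ we have $\Phi_g(x_k,x_i)=0$, that is,
$$x_k\,g(x_i^2z)=x_k^2\,g(x_iz)\qquad\text{for all }z\in A.\tag{6.3.2}$$

Take $z=1$ and a short line all of whose points are distant from $i$. If $g(x_i)\ne0$, then $g(x_i)=1$ and $g(x_i^2)\in V$. The labels $a$ and $d$ show that $g(x_i^2)$ has zero component on this line. The label $b$ then gives $b^2=0$, which is false. So $g(V)=0$.

Let $i,j$ have labels $a,b$ or $a,c$ on a line. Then $x_i^2x_j=x_ix_j^2=0$. By (6.3.2) and (6.3.1),
$$g(x_ix_j)\in\langle x_i\rangle\cap\langle x_j\rangle=0 .$$
The square of every element of $V$ is a sum of such products, so $g$ kills it.

Now $\Phi_g(x,y)(1)=g(xy^2)$, and symmetry gives $g(xy^2+x^2y)=0$. If $x,y$ are the variables labeled $b,d$ on a short line, then $xy^2+x^2y=x_m^*$, where $m$ is the point labeled $c$. These elements span $A_3$, hence $g(A_3)=0$.

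Therefore (6.3.2) and (6.3.1) apply to every pair $i\ne j$, and $g(A_2)=0$. Finally, for $z\in V$ we get $\Phi_g(x,y)(z)=g(xy^2z)$. By symmetry $g$ kills $A_3V=A_4$. ∎

**Lemma 6.4.** *If $A$ and $A'$ are rigid, then so is $A\otimes A'$.*

*Proof.* The ideal of $A\otimes A'$ is generated by $I$ and $I'$. A homomorphism of negative degree restricts on $I$ to an element of negative degree of $\operatorname{Hom}_S(I,A)\otimes A'$. By (1.2.1) this is a constant derivation. The same holds for $I'$, which proves (1.2.1) for the product.

Let $g\in\operatorname{End}A\otimes\operatorname{End}A'$ be as in (1.2.2). Taking $x,y\in V$ shows that $g$ has no component of negative degree in the first factor. The same holds for the second factor. So $g=0$. ∎

**6.5 (Proof of Theorem 1.1).** By (6.2–4), every power $L\times\dots\times L$ of the manifold of (6.1) has a rigid cohomology ring. These powers are closed, simply connected and spin, and their dimensions are the positive multiples of 8. Apply (1.3). ∎

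## References

- [AK06] S. Arkhipov and M. Kapranov, Toric arc schemes and quantum cohomology of toric varieties, Math. Ann. 335 (2006).
- [BCR98] J. Bochnak, M. Coste and M.-F. Roy, *Real algebraic geometry*, Springer, 1998.
- [BH61] A. Borel and A. Haefliger, La classe d'homologie fondamentale d'un espace analytique, Bull. Soc. Math. France 89 (1961).
- [BM92] R. Benedetti and A. Marin, Déchirures de variétés de dimension trois et la conjecture de Nash de rationalité en dimension trois, Comment. Math. Helv. 67 (1992).
- [BSWX26] S. Bai, E. Shelukhin, Y. Wang and G. Xu, A proof of the Arnold–Givental conjecture, arXiv:2608.27242.
- [BX26] S. Bai and G. Xu, Integral Hamiltonian Floer theory: Foundations, arXiv:2606.15847.
- [CGG22] E. Çineli, V. Ginzburg and B. Gürel, From pseudo-rotations to holomorphic curves via quantum Steenrod squares, IMRN (2022).
- [Com14] A. Comessatti, Sulla connessione delle superficie razionali reali, Ann. Mat. Pura Appl. 23 (1914).
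- [DL99] J. Denef and F. Loeser, Germs of arcs on singular algebraic varieties and motivic integration, Invent. Math. 135 (1999).
- [Dri02] V. Drinfeld, On the Grinberg–Kazhdan formal arc theorem, arXiv:math/0203263.
- [Fuk97] K. Fukaya, Morse homotopy and its quantization, in *Geometric topology*, AMS/IP, 1997.
- [GK00] M. Grinberg and D. Kazhdan, Versal deformations of formal arcs, Geom. Funct. Anal. 10 (2000).
- [IE78] A. Iarrobino and J. Emsalem, Some zero-dimensional generic singularities; finite algebras having small tangent space, Compositio Math. 36 (1978).
- [Iri23] H. Iritani, Quantum cohomology of blowups, arXiv:2307.13555.
- [Jel19] J. Jelisiejew, Elementary components of Hilbert schemes of points, J. London Math. Soc. 100 (2019).
- [Kha02] V. Kharlamov, Variétés de Fano réelles (d'après C. Viterbo), Astérisque 276 (2002).
- [KKPY25] L. Katzarkov, M. Kontsevich, T. Pantev and T. Y. Yu, Birational invariants from Hodge structures and quantum multiplication, arXiv:2508.05105.
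- [Kol98] J. Kollár, Real algebraic threefolds I, Collect. Math. 49 (1998); II, J. Amer. Math. Soc. 12 (1999); III, J. Math. Sci. 94 (1999); IV, in *Complex analysis and algebraic geometry*, de Gruyter, 2000.
- [Kol02] J. Kollár, The Nash conjecture for nonprojective threefolds, arXiv:math/0009108.
- [Mik97] G. Mikhalkin, Blowup equivalence of smooth closed manifolds, Topology 36 (1997).
- [MP11] C. McCrory and A. Parusiński, The weight filtration for real algebraic varieties, in *Topology of stratified spaces*, MSRI Publ. 58, 2011.
- [Nash52] J. Nash, Real algebraic manifolds, Ann. of Math. 56 (1952).
- [She20] E. Shelukhin, Pseudo-rotations and Steenrod squares, J. Mod. Dyn. 16 (2020).
- [SW22] P. Seidel and N. Wilkins, Covariant constancy of quantum Steenrod operations, J. Fixed Point Theory Appl. 24 (2022).
- [Thom54] R. Thom, Quelques propriétés globales des variétés différentiables, Comment. Math. Helv. 28 (1954).
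- [Tog73] A. Tognoli, Su una congettura di Nash, Ann. Scuola Norm. Sup. Pisa 27 (1973).
- [Wil20] N. Wilkins, A construction of the quantum Steenrod squares and their algebraic relations, Geom. Topol. 24 (2020).
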